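\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{exam}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Maximal blow-up rate for a degenerate Keller--Segel system]{Maximal blow-up rate and collapsing spheres for a degenerate Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degenerate Keller--Segel system with $1<m<2-\frac2n$, $n\ge3$, is considered without any symmetry assumption. Whenever $d=n-\frac2{2-m}$ is not an integer, we find the largest exponent with which the free energy can diverge at a blow-up time $T$. In three dimensions every solution satisfies $-\F\le C(T-t)^{-1/3}|\log(T-t)|^{2/3}$, and this rate is attained. The extremal singularities belong to a new family of type II solutions. Their whole mass gathers on a $k$-dimensional sphere, has a Lane--Emden profile across it, and collapses to a point by a mean curvature law. The fastest sphere has $k=\lfloor d\rfloor+1$, and it is faster than every radial solution. For $n\ge4$ the optimal exponent is a discontinuous function of $m$.
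\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of the degenerate Keller--Segel system in dimension $n\ge3$,
\begin{equation}\label{KS}
\left\{\begin{array}{ll}
\rho_t=\Delta\rho^m-\dv(\rho\nabla c),& x\in\R^n,\ t>0,\\[2pt]
-\Delta c=\rho,& x\in\R^n,\ t>0,\\[2pt]
\rho(x,0)=\rho_0(x),& x\in\R^n,
\end{array}\right.
\end{equation}
where $1<m<2-\frac2n$. Here $\rho$ is a density of cells \cite{KS} or of self-gravitating particles, and $c$ is its Newtonian potential. The datum is nonnegative and bounded, with finite mass and second moment. The maximal time of existence is denoted by $T$.

Much is known about which data blow up. For $n=2$ and $m=1$ the threshold is the mass $8\pi$ \cite{BDP}. For $n\ge3$, blow-up is possible exactly when $m\le2-\frac2n$ \cite{S1}. There is a critical mass at $m=2-\frac2n$ \cite{BCL}, and the exponent $m=\frac{2n}{n+2}$ was studied in \cite{CLW}. Between these two values, Chen and Wang \cite{CW} showed that, below an explicit level of the free energy, the $L^{2n/(n+2)}$ norm of the datum decides between global existence and divergence of $\|\rho(t)\|_{L^m}$. Further threshold results are in \cite{KNO,ZCL}.

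These criteria detect blow-up through the second moment. They do not say what the singularity looks like, or how fast it can form. For $m=1$, a radial imploding shell was predicted in \cite{HMV} and constructed in \cite{CGMN}, and blow-up on a fixed circle was constructed in \cite{HNS}. For the supercritical Schr\"odinger equation, Merle, Rapha\"el and Szeftel \cite{MRS} proved a universal bound on the blow-up speed of radial solutions, and showed that a collapsing shell attains it. We answer the corresponding question for \eqref{KS} among all solutions, radial or not. The extremal object turns out not to be a shell.

Three functionals will be used: the interaction energy, the free energy and the dissipation,
\[
\W=\frac12\int\rho c,\qquad \F=\frac1{m-1}\int\rho^m-\W,\qquad \D=\int\frac{|f|^2}{\rho},\quad\text{where } f=\rho\nabla c-\nabla\rho^m .
\]
They are related by
\begin{equation}\label{EI}
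\F(\rho(t_2))+\int_{t_1}^{t_2}\D(\rho(t))\,dt\le\F(\rho(t_1)),\qquad 0\le t_1<t_2<T .
\end{equation}
Put
\[
d=n-\frac2{2-m}\in(0,n-2),\qquad q=n-2-d .
\]
The scaling $\rho\mapsto\mu^{n-d}\rho(\mu x,\mu^{n-d}t)$ preserves \eqref{KS} and multiplies the mass by $\mu^{-d}$. \emph{We therefore take the mass equal to one.} For an integer $k$ with $d<k\le n-2$, define
\[
\kappa_k=\frac{k-d}{kq},\qquad \theta_k=\frac1{1+2\kappa_k}.
\]
Then $\kappa_k\le\frac1{n-2}$ and $\frac{n-2}n\le\theta_k<1$, with equality only for $k=n-2$. The exponent $\theta_k$ decreases as $k$ grows.

Our first result is a bound for all solutions.

\begin{thm}\label{thm1}
Assume that $d$ is not an integer. Let $k=\lfloor d\rfloor+1$, $\theta=\theta_k$, and
\[
\Gamma(\tau)=\begin{cases}\tau^{-1/3}|\log\tau|^{2/3},& n=3,\\ \tau^{-\theta},& n\ge4,\ d<1,\\ \tau^{-\theta}\exp\big(C\sqrt{|\log\tau|}\big),& d>1.\end{cases}
\]
There are $C,\tau_0>0$, depending only on $n$ and $m$, such that every solution with $T<\infty$ has the following properties, where $\tau=T-t$.
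\begin{enumerate}
\item $-\F(\rho(t))\le C\,\Gamma(\tau)$ whenever $\tau\le\tau_0$.
\item As $t\to T$, $\rho(t)$ converges in the Wasserstein distance $d_2$ to a probability measure $\rho_T$. For $t$ close to $T$,
\[
\frac1\tau\int_t^T\|\rho(t')\|_{L^m}^m\,dt'+\frac1\tau\, d_2(\rho(t),\rho_T)^2\le C\,\Gamma(\tau).
\]
\end{enumerate}
\end{thm}

The second result produces the solutions that saturate this bound. Let $d<k\le n-2$ and $N=n-k$, so that $N\ge2$ and $m>2-\frac2N$. Let $U$ be the Lane--Emden state of mass one in $\R^N$, with support $\overline B_a$ (see Proposition \ref{propU}). Write $x=(x',x'')\in\R^{k+1}\times\R^{N-1}$ and $\xi=(\xi_1,\xi'')\in\R\times\R^{N-1}$. To a solution that depends only on $(|x'|,x'',t)$ we attach a radius $R(t)$, a thickness $r(t)$ and a cross-section $u(\xi,t)$ by
\begin{equation}\label{param}
R^2=\int|x|^2\rho,\qquad |S^k|R^kr^{d-k}=1,\qquad \rho(x,t)=r^{d-n}\,u\Big(\frac{|x'|-R}{r},\frac{x''}{r},t\Big).
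\end{equation}
The aspect ratio $\eps=r/R$ is a constant multiple of $R^{d/(k-d)}$. Set
\[
\sigma=\frac1N\int_{\R^N}U\,(-\Delta)^{-1}U\quad(N\ge3),\qquad \sigma=\frac1{4\pi}\log\frac1\eps\quad(N=2).
\]

\begin{thm}\label{thm2}
Let $k$ be an integer with $d<k\le n-2$. There are $R_*,\delta_*>0$ with the following property. Let $\rho_0$ be a continuous function of $(|x'|,x'')$ with $\int x''\rho_0=0$ and
\begin{equation}\label{data}
R(0)\le R_*,\qquad \supp u(\cdot,0)\subset\overline B_{a+1},\qquad \|u(\cdot,0)-U\|_{L^\infty}\le\delta_* .
\end{equation}
Then $T<\infty$, and $\supp u(\cdot,t)\subset\overline B_{a+3}$ for all $t<T$. As $t\to T$,
\begin{equation}\label{law}
R\to0,\qquad\|u(\cdot,t)-U\|_{L^\infty}\to0,\qquad \dot R=-(1+o(1))\,\sigma r^{-q}\,\frac kR .
\end{equation}
Put $L=|\log\tau|$ if $k=n-2$, and $L=1$ otherwise. Then
\begin{equation}\label{rates}
-\F\asymp\frac{R^2}{\tau}\asymp\tau^{-\theta_k}L^{1-\theta_k},\qquad
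\|\rho\|_{L^m}^m\asymp\|\rho\|_{L^\infty}^{m-1}\asymp(\tau L)^{-\theta_k}.
\end{equation}
In particular $\rho(t)$ tends to the Dirac mass at the origin, and $\tau\|\rho(t)\|_{L^\infty}\to\infty$.
\end{thm}

\begin{rem}
Smooth data satisfying \eqref{data} exist (see the Appendix), and $d_2(\rho(t),\rho_T)=R$ for the resulting solutions. Taking $k=\lfloor d\rfloor+1$ shows that the exponent $\theta$ is optimal in all three estimates of Theorem \ref{thm1}. When $d<1$, the bounds on $\F$ and $d_2$ are optimal up to a constant factor. This covers every $m$ for $n=3$, and the whole range of \cite{CW} for $n=4$.
\end{rem}

\begin{rem}
Radial solutions satisfy $-\F\le C\tau^{-(n-2)/n}$ (Remark \ref{remrad}). Hence every solution of Theorem \ref{thm2} is faster than every radial one. The gain is a logarithm if $k=n-2$ and a power otherwise.
\end{rem}

\begin{rem}
Theorem \ref{thm1} leaves out the $n-3$ values of $m$ for which $d$ is an integer. We do not know whether the factor $\exp(C\sqrt{|\log\tau|})$ can be removed, and we prove no upper bound on $\|\rho(t)\|_{L^\infty}$. The stability in Theorem \ref{thm2} holds within the symmetry class, and no stability outside it is claimed.
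\end{rem}

\begin{exam}
For $n=3$ the extremal solution is a thin torus. Integrating \eqref{law} gives
\[
R^3\sim\frac{4-3m}{16\pi^2(m-1)}\,\tau|\log\tau|,\qquad \|\rho\|_{L^\infty}\asymp(\tau|\log\tau|)^{-\frac1{3(m-1)}} .
\]
For $n=4$ and $\frac43<m<\frac32$ one finds $\theta=\frac{m-1}{4m-5}$. For $n=5$ the optimal exponent jumps inside the range of \cite{CW}. It tends to $1$ as $m\downarrow\frac32$, where a circle is extremal, and to $\frac23$ as $m\uparrow\frac32$, where a $2$-sphere is extremal.
\end{exam}

The following known facts will be used.

\begin{prop}\label{proploc}
Let the dimension be at least $2$, and let $m>1$.
\begin{enumerate}
\item \textup{(\cite{BRB,BR,AB})} For data as above, \eqref{KS} has a unique weak solution that is bounded on compact subintervals of $[0,T)$. It is continuous in $L^1$, conserves mass and center of mass, and satisfies \eqref{EI}. If $T<\infty$, it is unbounded.
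\item \textup{(\cite{DiB})} A bounded weak solution of $\rho_t=\Delta\rho^m-\dv(\rho b)$, with $b$ bounded, has a local modulus of continuity depending only on these bounds. For continuous data this holds up to the initial time, with a modulus that depends also on that of the data.
\end{enumerate}
\end{prop}

As usual, a solution is classical where it is positive. A compact support remains for a short time inside any given neighborhood of it.

\begin{prop}[\cite{CHVY}; see also \cite{LY,CCV,KY}]\label{propU}
Let $N\ge2$ and $m>2-\frac2N$. Write $c_v$ for the Newtonian potential of $v$ in $\R^N$. The free energy in $\R^N$ has a minimizer $U$ among probability densities, which is continuous, radially decreasing and compactly supported. It is the only bounded, compactly supported probability density $v$ with center of mass $0$ and $\nabla v^m=v\nabla c_v$.
\end{prop}

Theorem \ref{thm1} follows from a lower bound on $\D$ by a power of $\W$. Inequalities of this kind were used by Winkler \cite{Win} to prove blow-up of radial solutions of the fully parabolic system. To find the optimal power without symmetry, we write $f$ as the divergence of a stress tensor. Negative free energy forces local averages of this tensor to have more than $d$ positive eigenvalues, hence at least $\lfloor d\rfloor+1$. A tensor of such rank with small divergence cannot concentrate on a set of smaller dimension. In qualitative form this principle is due to \cite{AS,ADHR}. We need a quantitative form that uses only the sign of the \emph{total} energy, and we prove it along the heat flow. Related uses of the heat flow appear in \cite{Sto,DGPR}. No result of these four papers is used.

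Section 2 contains the proof of Theorem \ref{thm1}, and Section 3 that of Theorem \ref{thm2}. The potential of a thin tube is computed in the Appendix.

\section{Upper bound on the blow-up rate}

In this section $d$ is not an integer, $k=\lfloor d\rfloor+1$, $\kappa=\kappa_k$, and constants depend only on $n$ and $m$. Since $n-k+1>n-d=\frac2{2-m}$, we have
\[
\lambda:=1-\frac2{n-k+1}>m-1 .
\]
Put $\delta=(\lambda-m+1)/7$.

\begin{prop}\label{main}
There are $c_0,C_0,y_0>0$ such that every bounded probability density with $\W\ge y_0$ and $\F\le\delta\W$ satisfies $\D\ge\Phi(\W)$, where
\[
\Phi(y)=c_0\begin{cases}y^4(\log y)^{-2},&n=3,\\ y^{2+2\kappa},&n\ge4,\ d<1,\\ y^{2+2\kappa}\exp\big(-C_0\sqrt{\log y}\big),&d>1.\end{cases}
\]
\end{prop}

Steps 1--4 prove the proposition, and Step 5 deduces Theorem \ref{thm1}. We may assume $\D<\infty$, so that $\|f\|_{L^1}\le\sqrt\D$. With $P=\rho^m$, the hypothesis $\F\le\delta\W$ gives
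\begin{equation}\label{neg}
\int P\le(\lambda-6\delta)\W .
\end{equation}

\medskip
{\bf Step 1.} The case $d<1$.

Here $k=1$ and $\lambda=1-\frac2n$. For a bounded Lipschitz vector field $X$,
\begin{equation}\label{vir}
\int f\cdot X=\int P\dv X-\frac1{2|S^{n-1}|}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^n}\rho(x)\rho(y)\,dx\,dy .
\end{equation}
Fix $R>0$. Call a ball of radius $s$ \emph{heavy} if its mass exceeds $s/R$. By Vitali's lemma there are disjoint heavy balls $B_j$ such that each heavy ball lies in some $5B_j$. Their radii add up to at most $R$.

Let $E_i$ be the projection of $\bigcup5B_j$ on the $i$-th axis, and put $X_i(x)=|E_i\cap(-\infty,x_i)|$. Then $|X_i|\le10R$ and $\dv X\le n$. The integrand of the double integral in \eqref{vir} is nonnegative. Moreover $X(x)-X(y)=x-y$ when $x$ and $y$ lie in the same heavy ball.

Let $s(x)$ be the supremum of the radii of the heavy balls centered at $x$, with $s(x)=0$ if there are none. Since $n\int P-(n-2)\W\le-6n\delta\W$, we obtain
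\begin{equation}\label{cover}
10\sqrt n\,R\sqrt\D\ge6n\delta\W-C\W',\qquad \W'=\iint_{|x-y|\ge s(x)}\frac{\rho(x)\rho(y)}{|x-y|^{n-2}}\,dx\,dy .
\end{equation}
Let $\M\rho$ be the maximal function. The ball $B(x,s)$ is not heavy for $s>s(x)$, so
\[
\W'\le C\int\rho(x)\int_0^\infty\min\Big\{s^n\M\rho(x),\frac sR,1\Big\}s^{1-n}\,ds\,dx .
\]
By the maximal theorem and \eqref{neg}, $\int\rho\,(\M\rho)^{m-1}\le C\W$.

Let $n\ge4$ and $p=\frac{n-3}{n-1}$. The condition $d<1$ means $p<m-1$, and $\kappa(1-p)=1-\frac p{m-1}$. The inner integral is at most $CR^{p-1}(\M\rho)^p$. Jensen's inequality gives $\W'\le CR^{p-1}\W^{p/(m-1)}$. For $R=K\W^{-\kappa}$ this is $CK^{p-1}\W$.

Let $n=3$ and $R\le1$. The inner integral is at most $CR^{-1}\log(2+\M\rho)$, so $\W'\le CR^{-1}\log\W$. For $R=K\W^{-1}\log\W$ this is $C\W/K$.

In both cases we fix $K$ large. Then \eqref{cover} gives $\D\ge c_0\W^2/R^2$, which proves the proposition for $d<1$.

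\begin{rem}\label{remrad}
Let $\rho$ be radial with $\F\le0$, and let $m\in(1,2-\frac2n)$ be arbitrary. Use \eqref{vir} with $X_i=\max\{-R,\min\{x_i,R\}\}$. By Newton's theorem $\int_{|x|>R}\rho c\le CR^{2-n}$. Hence
\[
CR\sqrt\D\ge\big(n-2-n(m-1)\big)\W-CR^{2-n}.
\]
Taking $R=K\W^{-1/(n-2)}$ gives $\W^{2+2/(n-2)}\le C\D$. The argument of Step 5 then yields $-\F\le C\tau^{-(n-2)/n}$.
\end{rem}

{\bf Step 2.} Heat extension of the stress tensor.

Put $g=\frac12|\nabla c|^2$ and $A=(g-P)I-\nabla c\otimes\nabla c$. Then $\int g=\W$ and $\dv A=f$. For $s>0$ write $\varphi_s=e^{s\Delta}\varphi$, and define on $\R^n\times(0,\infty)$
\begin{gather*}
\nu=(g+P+\W\rho)_s,\qquad w=\log\nu,\qquad \bar A=\frac{A_s}\nu,\qquad H=|\nabla^2c_s|,\\
\tilde g=g_s-\tfrac12|\nabla c_s|^2,\qquad \zeta=\frac{\lambda\tilde g-P_s}{\nu}-\delta .
\end{gather*}
We have $\int\nu\,dx\le3\W$, $0\le\tilde g\le g_s$, $|\bar A|\le C$ and $-2\le\zeta\le1$.

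The Gaussian kernel gives
\begin{equation}\label{gauss}
\nabla^2w\ge-\frac I{2s},\qquad H^2\le\frac{n\nu}{s},\qquad |f_s|^2\le\frac\nu\W\Big(\frac{|f|^2}\rho\Big)_s .
\end{equation}
Indeed $\nabla^2w+\frac I{2s}$ is a covariance matrix, and the other two bounds are Cauchy--Schwarz inequalities. Furthermore $(\partial_s-\Delta)\tilde g=H^2$, so
\begin{equation}\label{Hint}
\int\tilde g\,dx=\int_0^s\!\!\int H^2,\qquad \int_0^\infty\!\!\int H^2\,dx\,ds=\W .
\end{equation}

\begin{lem}\label{rank}
At every point where $\zeta>0$, the matrix $\bar A$ has at least $k$ eigenvalues larger than $\delta$.
\end{lem}

\begin{proof}
The matrix $(\nabla c\otimes\nabla c)_s$ is nonnegative with trace $2g_s$. So at most $n-k$ of its eigenvalues exceed $2g_s/(n-k+1)$. Thus $A_s$ has $k$ eigenvalues that are at least $\lambda g_s-P_s$, and $\lambda g_s-P_s\ge\lambda\tilde g-P_s>\delta\nu$.
\end{proof}

Introduce the operator $\LL=\Delta+2\nabla w\cdot\nabla-\partial_s$. Direct computation gives
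\begin{equation}\label{Lid}
\LL\bar A=0,\qquad \LL\zeta=-\frac{\lambda H^2}\nu,\qquad \LL w=|\nabla w|^2,\qquad -\frac d{ds}\int\nu\Theta=\int\nu\,\LL\Theta ,
\end{equation}
the last for the bounded functions $\Theta$ used below. There are no boundary terms at infinity. Indeed, locally uniformly in $s>0$, all integrands are dominated by convolutions of $L^1$ functions with integrable kernels.

Take $\Theta=\zeta^2+|\bar A|^2$ and use \eqref{Hint}. This gives
\begin{equation}\label{Gint}
\int_0^\infty\G(s)\,ds\le C\W,\qquad\text{where }\ \G(s)=\int\nu\big(|\nabla\zeta|^2+|\nabla\bar A|^2\big)\,dx .
\end{equation}

\medskip
{\bf Step 3.} An almost monotone quantity.

Let $0<\gamma<k-d$, $k'=k-\gamma$, $0<\eta\le\gamma/(6n)$ and $R>0$. The function
\[
\ell=\log\Big(\frac{R^{k'}s^{(n-k')/2}\,\nu}{3\W}\Big)
\]
is the logarithm of the $k'$-dimensional density of $\nu$ at scale $\sqrt s$. Let $\chi(y)=(1+e^y)^{-1}$, so that $|\chi''|\le|\chi'|\le1$. Define
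\[
\mathcal I(s)=\int\nu\,\zeta_+^2\,\chi(\eta\ell)\,dx .
\]

\begin{lem}\label{mono}
For all $s>0$,
\[
\mathcal I'(s)\le2\int\chi(\eta\ell)H^2\,dx+\frac{C\eta}\gamma\Big(\G(s)+\frac\D\W\Big).
\]
\end{lem}

\begin{proof}
Put $\omega=\zeta_+^2|\chi'(\eta\ell)|\le1$, $\G_1=\G+\D/\W$, and
\[
J=\int\nu\omega|\nabla w|^2,\qquad J_0=\frac1{2s}\int\nu\omega .
\]
By \eqref{Lid}, $\LL\ell=|\nabla w|^2-\frac{n-k'}{2s}$ and $\LL(\zeta_+^2)\ge-2H^2/\nu$. The product rule then gives
\begin{equation}\label{Iprime}
\mathcal I'\le2\int\chi(\eta\ell)H^2+\eta\Big[(1+\eta)J+4\sqrt{J\G}-(n-k')J_0\Big].
\end{equation}

We now compare $J$ with $J_0$. Choose $\psi\in C_c^\infty(-\delta,\delta)$ with $0\le\psi\le1$ and $\psi(0)=1$, and let $Q=\psi(\bar A)$. Then $0\le Q\le I$ and $|\nabla Q|\le C|\nabla\bar A|$. Also $I-Q=Z\bar A$ for a matrix $Z$ with $|Z|\le C$. By Lemma \ref{rank}, $\operatorname{tr}Q\le n-k$ wherever $\omega>0$.

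We have $|\nabla\omega|\le2\sqrt\omega\,|\nabla\zeta|+\eta\omega|\nabla w|$. Integrating by parts and using the first inequality in \eqref{gauss},
\begin{align*}
\int\nu\omega\,\nabla w\cdot Q\nabla w&=-\int\nu\omega\,Q:\nabla^2w-\int\nu\,\nabla w\cdot\dv(\omega Q)\\
&\le(n-k)J_0+\eta J+C\sqrt{J\G}.
\end{align*}
For the remaining directions, the equation $\dv A=f$ reads $\nu\bar A\nabla w=f_s-\nu\dv\bar A$. By the third inequality in \eqref{gauss},
\[
\int\nu\omega\,\nabla w\cdot(I-Q)\nabla w\le C\int\omega|\nabla w|\big(|f_s|+\nu|\nabla\bar A|\big)\le C\sqrt{J\G_1}.
\]
Adding the two estimates gives $(n-k)J_0\ge(1-\eta)J-C\sqrt{J\G_1}$.

Since $1+\frac\gamma n\le\frac{n-k'}{n-k}\le2$, the bracket in \eqref{Iprime} is at most
\[
\Big(3\eta-\frac\gamma n\Big)J+C\sqrt{J\G_1}\le-\frac\gamma{2n}J+C\sqrt{J\G_1}\le\frac C\gamma\,\G_1 .\qedhere
\]
\end{proof}

\medskip
{\bf Step 4.} The case $d>1$.

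Let $b\ge6n$ and $K\ge1$ be constants to be fixed, and let $\W$ be large. Choose
\[
\gamma=(\log\W)^{-1/2},\qquad\eta=\gamma/b,\qquad r=\W^{-1/q},\qquad R^{k'}=e^{K/\eta}\gamma^{-4}r^{k'-d}.
\]
Since $\kappa-C\gamma\le\frac{k'-d}{k'q}\le\kappa\le\frac1{n-2}$ and $k\le n-2$, we have
\begin{equation}\label{Rbounds}
R^{2-n}\le\gamma^4\W,\qquad R\le\W^{-\kappa}\exp\big(C_{b,K}\sqrt{\log\W}\big).
\end{equation}
It is therefore enough to prove $\D R^2>\W^2$. Suppose that $\D R^2\le\W^2$.

At $s=R^2$ we have $\nu\le3\W R^{-n}$, hence $\ell\le0$. Also $\|\nabla c_s\|_{L^2}^2\le CR^{2-n}$. By \eqref{neg} and \eqref{Rbounds},
\[
\int\nu\zeta\ge6\delta\W-CR^{2-n}-3\delta\W\ge2\delta\W .
\]
Cauchy--Schwarz gives $\mathcal I(R^2)\ge\frac12\delta^2\W$. On the other hand $\mathcal I(s)\le\int\tilde g\to0$ as $s\to0$.

Integrate Lemma \ref{mono} over $(0,R^2)$. Using \eqref{Hint}, \eqref{Gint} and $\chi(y)\le e^{-y}$, we get
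\[
\tfrac12\delta^2\W\le2\iint_{\{\eta\ell\le K\}}H^2\,dx\,ds+\Big(2e^{-K}+\frac Cb\Big)\W .
\]
Here $C$ does not depend on $b$ or $K$. Fix $b$ and $K$ so large that
\begin{equation}\label{contra}
\iint_{\{\eta\ell\le K\}}H^2\,dx\,ds\ge\tfrac18\delta^2\W .
\end{equation}

We show that the left side is $o(\W)$. On $\{\eta\ell\le K\}$, the second inequality in \eqref{gauss} and the choice of $R$ give
\[
H\le\Lambda(s):=C\gamma^2r^{d-n}(s/r^2)^{-\alpha},\qquad\alpha=\frac{n-k'+2}4 .
\]
Because $d<k'\le n-2-\gamma$,
\[
\alpha\ge1+\frac\gamma4,\qquad \alpha(2-m)\le\frac{n-d+2}{2(n-d)}<1 .
\]
The operator $\nabla^2(-\Delta)^{-1}$ is bounded on $L^m$ and of weak type $(1,1)$ \cite{Stein}. Since $\int\rho^m\le\W$ and $\int\rho=1$, for each $s$
\[
\int_{\{H\le\Lambda\}}H^2\,dx\le C\min\{\Lambda^{2-m}\W,\ \Lambda\}.
\]
Use the first bound for $s<r^2$ and the second for $s>r^2$. As $(n-d)(2-m)=2$ and $r^{d-n+2}=\W$, we find
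\[
\iint_{\{\eta\ell\le K\}}H^2\,dx\,ds\le C\big(\gamma^{2(2-m)}+\gamma\big)\W .
\]
This contradicts \eqref{contra} for large $\W$. Proposition \ref{main} is proved.

\medskip
{\bf Step 5.} Proof of Theorem \ref{thm1}.

Enlarge $y_0$ so that $\Phi(y)/y^{2+\kappa}$ increases on $[y_0,\infty)$. For small $\tau$ let $Y(\tau)\ge y_0$ solve $\tau\Phi(Y)=Y$. Then
\begin{equation}\label{Y}
Y(\tau)\le C\Gamma(\tau),\qquad Y(\tau/2)\le2^{1/(1+\kappa)}Y(\tau).
\end{equation}

The function $y(t)=-\F(\rho(t))$ is continuous and nondecreasing, and $\W\ge y$. Suppose $y(t)\ge y_0$. By \eqref{EI} and Proposition \ref{main}, $y(t_2)\ge y(t_1)+\int_{t_1}^{t_2}\Phi(y)$ for $t\le t_1<t_2<T$. Since $y$ is finite before $T$,
\begin{equation}\label{life}
T-t\le\int_{y(t)}^\infty\frac{dy}{\Phi(y)}\le\frac{y(t)}{\Phi(y(t))}.
\end{equation}
Hence $y(t)\le Y(T-t)$, which proves (1). At $t=0$, \eqref{life} also bounds the lifespan by the initial energy alone.

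For (2), let $\tau$ be so small that $Y=Y(\tau)\ge\F(\rho_0)$, and let $E=(T-\tau,T-\tau/2)$. By \eqref{EI} and \eqref{Y}, $\int_E\D\le3Y$. At times when $\W\ge Y/\delta$, Proposition \ref{main} applies and gives $\D\ge\W\,\Phi(Y)/Y=\W/\tau$. Therefore
\[
\int_E\!\int\rho^m\le(m-1)\int_E(\W+Y)\le C\tau Y,\qquad\int_E\sqrt\D\le C\sqrt{\tau Y}.
\]
By \eqref{Y}, both bounds can be summed over dyadic values of $\tau$. Finally $d_2(\rho(t_1),\rho(t_2))\le\int_{t_1}^{t_2}\sqrt\D$ by \cite[Theorem 8.3.1]{AGS}. This proves (2). \qed

\section{Blow-up along collapsing spheres}

Now $k$ is any integer with $d<k\le n-2$, and $N=n-k$. The symmetry of the datum and the condition $\int x''\rho=0$ are preserved by the flow. We show that the property
\begin{equation}\label{H}
\supp u(\cdot,t)\subset\overline B_{a+3},\qquad\|u(\cdot,t)-U\|_{L^\infty}\le\delta_1
\end{equation}
persists up to $T$, for a suitable fixed $\delta_1$.

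\subsection{Time derivative of the radius}

Assume \eqref{H}, and let $R$ be small. The normalizations of the mass, of $\int x''\rho$ and of $\int|x|^2\rho$ read
\[
\int u\,(1+\eps\xi_1)^k\,d\xi=1,\qquad\int\big(\xi'',\ 2\xi_1+\eps|\xi|^2\big)\,u\,(1+\eps\xi_1)^k\,d\xi=0 .
\]
Thus $u$ has mass $1+O(\eps)$ and center of mass $O(\eps)$.

Write $o(1)$ for terms that vanish as $\eps+\|u-U\|_{L^\infty}\to0$. By \eqref{param} and Lemma \ref{tube} in the Appendix,
\begin{equation}\label{energies}
\int\rho^m=r^{-q}\Big(\int U^m+o(1)\Big),\qquad\W=(1+o(1))\,\frac N2\,\sigma r^{-q}.
\end{equation}
For $N\ge3$, multiplying $\nabla U^m=U\nabla c_U$ by $\xi$ gives $\int U^m=\frac{N-2}2\sigma$. For $N=2$ we have $\sigma\to\infty$. So in both cases $\int\rho^m=(\frac{N-2}2+o(1))\sigma r^{-q}$.

The second moment identity is $R\dot R=n\int\rho^m-(n-2)\W$. Consequently
\begin{equation}\label{ode}
R\dot R=-(k+o(1))\,\sigma r^{-q},\qquad\F=-\Big(\frac N2-\frac{N-2}{2(m-1)}+o(1)\Big)\sigma r^{-q}.
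\end{equation}
The constant in the formula for $\F$ is positive, because $m>2-\frac2N$.

Fix $\delta_1,R_1>0$ so small that \eqref{H} and $R\le R_1$ imply
\begin{equation}\label{ode2}
-2k\sigma r^{-q}\le R\dot R\le-\tfrac k2\sigma r^{-q}.
\end{equation}
In particular, if $R(0)\le R_1$, then $R$ decreases for as long as \eqref{H} holds.

\subsection{Rigidity of the cross-section}

\begin{lem}\label{rigid}
Let $\rho_i$ be solutions with continuous symmetric data as in Theorem \ref{thm2}, with $R_i(0)\le R_1$ and $\supp u_i(\cdot,0)\subset\overline B_{a+1}$. Assume that \eqref{H} holds on $[0,t_i]$ and that $R_i(t_i)\to0$. Put $S_i=t_i/r_i(t_i)^{n-d}$. Suppose that either $S_i\to\infty$ or $\|u_i(\cdot,0)-U\|_{L^\infty}\to0$. Then
\[
\|u_i(\cdot,t_i)-U\|_{L^\infty}\to0,\qquad\text{and}\qquad\supp u_i(\cdot,t_i)\subset\overline B_{a+2}\ \text{ for large }i .
\]
\end{lem}

\begin{proof}
It suffices to prove both claims along a subsequence. We may therefore assume $S_i\to S_\infty\in[0,\infty]$. Write $R_i,r_i,\eps_i$ for the values at time $t_i$. Freeze the frame at that time by setting
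\[
v_i(\xi,s)=r_i^{n-d}\rho_i(x,t_i+r_i^{n-d}s),\qquad|x'|=R_i+r_i\xi_1,\quad x''=r_i\xi'',\quad-S_i\le s\le0 .
\]
By \eqref{ode2}, on a bounded interval of $s$ the radius changes by
\[
O\Big(\frac{r_i^2}{R_i}\log\frac1{\eps_i}\Big)=o(r_i).
\]
So on such intervals $v_i$ is bounded and supported in $B_{a+3+o(1)}$. Its mass is $1+o(1)$ and its center of mass is $o(1)$. It solves
\[
\partial_sv_i=j_i^{-1}\dv\big(j_i(\nabla v_i^m-v_i\nabla c_i)\big),\qquad j_i=(1+\eps_i\xi_1)^k .
\]
By Lemma \ref{tube}, $\nabla c_i-\nabla c_{v_i}\to0$ uniformly on $B_{a+6}$.

\emph{Identification of the limit.} Apply Proposition \ref{proploc}(2) to the rescaled solutions in $\R^n$. It shows that the $v_i$ are equicontinuous on bounded time intervals. If $S_\infty<\infty$, this holds up to $s=-S_i$, since the data then converge uniformly to $U$. The usual local energy estimate bounds $\nabla v_i^m$ in $L^2_{\rm loc}$.

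A subsequence therefore converges, uniformly on bounded time intervals, to a weak solution $v$ of the Keller--Segel system in $\R^N$. This solution is bounded and supported in $\overline B_{a+3}$, with mass $1$ and center of mass $0$. By Proposition \ref{proploc}(1) it satisfies the $N$-dimensional energy inequality.

If $S_\infty<\infty$, then $v(\cdot,-S_\infty)=U$. If $S_\infty=\infty$, the free energy of $v$ is bounded, so its dissipation tends to $0$ along some sequence $s_l\to-\infty$. By equicontinuity, a subsequence of $v(\cdot,s_l)$ converges uniformly to a stationary state. That state is $U$, by Proposition \ref{propU}.

In both cases the free energy of $v$ never exceeds that of the minimizer $U$. Hence the dissipation vanishes and $v\equiv U$. This proves the first claim.

\emph{Confinement of the support.} We use a barrier in the attracting field, in the spirit of \cite{Yao}. Let $\Omega=\{a+1\le|\xi|\le a+5\}$. On $\Omega$, and on bounded time intervals, $v_i\to0$ and $\nabla c_i\to\nabla c_U$ uniformly. So there is $\beta>0$, depending only on $a$ and $N$, such that $\frac\xi{|\xi|}\cdot\nabla c_i\le-2\beta$ there for large $i$.

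Where it is positive, $h=\frac m{m-1}v_i^{m-1}$ is a classical solution of
\begin{equation}\label{pressure}
h_s=(m-1)h\big(\Delta h+\nabla\log j_i\cdot\nabla h+v_i\big)+|\nabla h|^2-\nabla h\cdot\nabla c_i .
\end{equation}
Choose a starting time $s_0$ and a radius $\varrho(s)$ as follows.
\begin{itemize}
\item If $S_i\ge2/\beta$, put $s_0=-2/\beta$ and $\varrho(s)=a+2-\beta s$.
\item Otherwise, put $s_0=-S_i$ and $\varrho(s)=a+2$.
\end{itemize}
In both cases $\supp h(\cdot,s_0)\subset B_{\varrho(s_0)-1/2}$ for large $i$. For $\mu,\eta\in(0,1)$ define
\[
\bar h=\mu\,\Sigma(\varrho(s)-|\xi|),\qquad\Sigma(y)=\eta\log(1+e^{y/\eta}).
\]
For $|y|\le3$, and uniformly in $\eta$, we have
\[
\Sigma>y_+,\qquad0<\Sigma'<1,\qquad\Sigma\Sigma''\le\Sigma',\qquad\Sigma\le C\Sigma' .
\]

Once $\mu$ is fixed and $i$ is large, $h<\bar h$ on the parabolic boundary of $\Omega\times[s_0,0]$, for every $\eta$. Suppose that $h$ touches $\bar h$ at a first interior point. There $h=\bar h>0$, so \eqref{pressure} applies, and $v_i\le C\mu^{1/(m-1)}\le C\mu$. We obtain
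\[
-\beta\mu\Sigma'\le\bar h_s\le h_s\le(C\mu^2-2\beta\mu)\Sigma' ,
\]
with $C$ independent of $\mu$, $\eta$ and $i$. This is impossible if $\mu<\beta/C$. Hence $h<\bar h$. Letting $\eta\to0$ gives $h(\xi,0)\le\mu(a+2-|\xi|)_+$ on $\Omega$, which is the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

We claim that \eqref{H} holds on $[0,T)$ if $R_*$ and $\delta_*$ are small enough. Otherwise there are solutions with $R_i(0)\to0$ and $\|u_i(\cdot,0)-U\|_{L^\infty}\to0$, for which \eqref{H} holds on a maximal interval $[0,t_i]$ ending before the blow-up time. Since $R_i(t_i)\le R_i(0)$, Lemma \ref{rigid} applies. It shows that both conditions in \eqref{H} hold at $t_i$ with room to spare. By continuity of the solution and finite propagation of the support, they hold beyond $t_i$. This is a contradiction.

Now \eqref{ode2} holds on $[0,T)$. So $R^2$ decreases at a rate bounded away from zero, and $T<\infty$. Since $\|\rho\|_{L^\infty}\asymp r^{d-n}$ must be unbounded, $R\to0$.

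Apply Lemma \ref{rigid} to this single solution, with any sequence $t_i\to T$. Then $S_i\to\infty$, and so $u(\cdot,t)\to U$ uniformly. Together with \eqref{ode} this gives \eqref{law}.

Finally, $r^{-q}$ is a constant multiple of $R^{-1/\kappa_k}$. Moreover $\sigma\asymp|\log R|$ if $k=n-2$, and $\sigma$ is constant otherwise. Integrating \eqref{ode} gives
\[
\tau\asymp\frac{R^2r^q}{\sigma},\qquad\text{that is,}\qquad R^2\asymp(\tau L)^{1-\theta_k},\quad r^{-q}\asymp(\tau L)^{-\theta_k}.
\]
With \eqref{energies}, \eqref{ode} and $(n-d)(m-1)=q$, this proves \eqref{rates}. Also $\tau\|\rho\|_{L^\infty}\asymp\eps^{-2}/\sigma\to\infty$. \qed

\section*{Appendix}
\setcounter{section}{1}\setcounter{lem}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}
\renewcommand{\thelem}{A.\arabic{lem}}

\begin{lem}\label{tube}
Let $0\le u\le C_1$ be supported in $B_{a+4}\subset\R^N$, with $\int u\,(1+\eps\xi_1)^kd\xi=1$. Let $c^\eps(\xi)$ be the Newtonian potential in $\R^n$ of $u(|x'|-\eps^{-1},x'')$, evaluated at $|x'|=\eps^{-1}+\xi_1$, $x''=\xi''$. As $\eps\to0$, uniformly in $u$ and in $|\xi|\le a+6$,
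\[
\nabla c^\eps-\nabla c_u\to0,\qquad c^\eps-c_u\to0\ \ (N\ge3),\qquad c^\eps=\frac1{2\pi}\log\frac1\eps+O(1)\ \ (N=2).
\]
\end{lem}

\begin{proof}
Take two points with cross-section coordinates $\xi,\bar\xi$, lying over the points $p_0,p$ of the sphere $\eps^{-1}S^k$. Their squared distance is
\[
|\xi-\bar\xi|^2+(1+\eps\xi_1)(1+\eps\bar\xi_1)|p-p_0|^2 ,
\]
and the volume element is $(1+\eps\bar\xi_1)^k\,d\bar\xi\,dp$.

The set $\{|p-p_0|\le l\}$ has measure at most $Cl^k$. Hence the region $|p-p_0|>l$ contributes $O(l^{1-N})$ to $\nabla c^\eps$. If $N\ge3$, it contributes $O(l^{2-N})$ to $c^\eps$.

For fixed $l$, the region $|p-p_0|\le l$ converges to a flat disc. The kernels, integrated in $p$, are dominated by $C|\xi-\bar\xi|^{1-N}$. Integrating the $n$-dimensional kernel over $\R^k$ gives the $N$-dimensional one (for $N=2$, at the level of gradients). Letting $\eps\to0$ and then $l\to\infty$ proves the first two statements.

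If $N=2$, then $n-2=k$. The region $|p-p_0|\le1$ contributes $O(1)$ to $c^\eps$. The rest contributes
\[
\frac{|S^{k-1}|}{k|S^{k+1}|}\log\frac1\eps+O(1)=\frac1{2\pi}\log\frac1\eps+O(1).\qedhere
\]
\end{proof}

It remains to exhibit smooth data satisfying \eqref{data}. Let $V$ be a radial mollification of $U$, supported in $B_{a+1/2}$, with $\|V-U\|_{L^\infty}<\delta_*/2$. For small $R$, with $r$ given by \eqref{param}, put
\[
\rho_0(x)=\mu\,r^{d-n}\,V\Big(\frac{|x'|-R}r,\frac{x''}r\Big),
\]
where $\mu=1+O(\eps)$ makes the mass equal to one. Then $R(0)=R+O(\eps r)$, so $u(\cdot,0)\to V$ uniformly as $R\to0$. Thus \eqref{data} holds for small $R$.

\end{document}
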